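\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rel}{rel}

\title{An Algebra of Vector-Valued Elliptic Commuting Variables\\ and the Centre of the Feigin--Odesskii Algebras}
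\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the notion of elliptic commuting variables by letting the variables be vectors and the elliptic weights be values of Belavin's $R$-matrix. With the resulting algebra we prove Odesskii's conjecture on the centre of the elliptic algebras $Q_{n,k}(E,\tau)$: for all coprime $n>k\ge1$, every complex elliptic curve $E$ and every point $\tau$ of infinite order, the centre is a polynomial ring in $c=\gcd(n,k+1)$ elements of degree $n/c$. These elements are the coefficients of a quantum determinant. The proof rests on the irreducibility of the spaces of normally ordered monomials and on a factorization theorem for $L$-operators with entries in a division ring.
\end{abstract}

\section{Introduction}\label{sec:intro}

A noncommutative algebra is often best understood by expressing its generators through auxiliary variables that can be brought into a normal order. The $q$-commuting variables are the prototype. Schlosser~\cite{S} studied an elliptic version, in which each of the variables $X_1,\dots,X_r$ shifts a set of commuting parameters, and interchanging two variables produces a quotient of theta functions. A scalar consistency relation among these weights makes the ordered monomials $X_1^{k_1}\cdots X_r^{k_r}$ a basis, and this leads to an elliptic multinomial theorem. Variables of a similar kind occur in the functional realizations of Feigin and Odesskii, see~\cite{Od}.

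In this paper each variable becomes a vector and each weight a matrix. The consistency relation is then the Yang--Baxter equation, and an ordered monomial becomes a tensor product of $r$ deformed symmetric powers. The gain is that these tensor products are irreducible modules, so that Schur's lemma applies to fractions of them. Our purpose is to use this to determine the centre of the Feigin--Odesskii algebras $Q_{n,k}(E,\tau)$.

These algebras were introduced in~\cite{FO} as generalizations of Sklyanin's algebra $Q_{4,1}$~\cite{Sk}. They deform the polynomial ring in $n$ variables. Tate and Van den Bergh~\cite{TV} established their homological properties for $k=1$. For all $k$ and for $\tau$ of infinite order, Chirvasitu, Kanda and Smith~\cite{CKS} proved that they are Koszul and have the Hilbert series of a polynomial ring. Central elements have been basic to the subject from its beginning. Sklyanin found two of degree two in $Q_{4,1}$, and the central cubic of $Q_{3,1}$ governs the module theory of that algebra~\cite{ATV}.

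To give the definition, let $\Lambda=\Z+\Z\eta$ with $\operatorname{Im}\eta>0$, let $E=\C/\Lambda$, and write $e(z)={\rm e}^{2\pi\sqrt{-1}z}$. For $\alpha\in\Z/n\Z$ put
\[
\theta_\alpha(z)=e\Bigl(\alpha z+\frac{\alpha+\alpha(\alpha-n)\eta}{2n}\Bigr)
\prod_{j=0}^{n-1}\vartheta\Bigl(z+\frac{j+\alpha\eta}n\Bigr),\qquad
\vartheta(z)=\sum_{l\in\Z}(-1)^le\Bigl(lz+\frac{l(l-1)\eta}2\Bigr).
\]
For coprime $n>k\ge1$ and $n\tau\notin\Lambda$, the algebra $Q_{n,k}(E,\tau)$ has generators $x_i$, $i\in\Z/n\Z$, of degree one, and relations
\[
\sum_{l\in\Z/n\Z}\frac{\theta_{j-i+(k-1)l}(0)}{\theta_{j-i-l}(-\tau)\theta_{kl}(\tau)}\,x_{j-l}x_{i+l}=0,\qquad i,j\in\Z/n\Z.
\]
We shall mostly work with the odd Jacobi theta function $\theta(w)$, whose zero set is $\Lambda$, and with
\[
\phi(w,\sigma)=\frac{\theta'(0)\theta(w+\sigma)}{\theta(w)\theta(\sigma)},\qquad
\phi(w+1,\sigma)=\phi(w,\sigma),\qquad \phi(w+\eta,\sigma)=e(-\sigma)\phi(w,\sigma).
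\]

The statement we are concerned with is that the centre is a polynomial ring,
\begin{equation}\label{eq:conj}
Z\bigl(Q_{n,k}(E,\tau)\bigr)=\C[z_1,\dots,z_c],\qquad c=\gcd(n,k+1),\qquad \deg z_i=n/c.
\end{equation}
Odesskii~\cite[\S3]{Od} records \eqref{eq:conj} for generic $E$ and $\tau$, and conjectures it for every $E$ and every $\tau$ of infinite order. To our knowledge, complete proofs for all such $\tau$ were available only for $Q_{3,1}$ \cite{ATV}, for $Q_{4,1}$ \cite{LS}, and in the commutative case $k=n-1$. Deformation arguments do not reach the conjecture, since they allow the centre to be larger on countably many subvarieties of the parameter space. We prove it in full in Theorem~\ref{thm:main}.

The paper proceeds as follows. In Section~\ref{sec:weights} we present $Q_{n,k}(E,\tau)$ by an $L$-operator of size $n/c$ between two different Belavin $R$-matrices, and we discuss its quantum determinant, in the sense of Kulish and Sklyanin~\cite{KS}. The presentation uses a matrix version of the $R$-operator of Shibukawa--Ueno and Felder--Pasquier~\cite{FP,SU}, and is close in spirit to Polishchuk's construction of $r$-matrices from pairs of bundles~\cite{P1}. In Section~\ref{sec:alg} we attach vector-valued elliptic commuting variables to the zeros of an $L$-operator. Each variable shifts one zero, as in Van den Bergh's translation principle for $Q_{4,1}$ \cite{VdB}, and the $L$-operator is a quantum moment map for them (cf.~\cite{Lu}). In Section~\ref{sec:fact} we use these variables to split zeros off an $L$-operator. This is a noncommutative counterpart of the factorization of matrix theta functions (cf.~\cite{Od2}), and it yields $L$-operators with a prescribed quantum determinant. Section~\ref{sec:centre} contains the proof of the conjecture.

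\section{Matrix weights, $L$-operators and quantum determinants}\label{sec:weights}

Let $N\ge1$, let $\sigma\in\C$ have infinite order in $E$, and put $\hbar=N\sigma$. Subscripts on operators indicate tensor slots, and $P$ is the flip.

A stable vector bundle $A$ on $E$ of rank $N$ has degree $a$ coprime to $N$, and it is determined by its rank and its determinant~\cite{At}. We describe it by an $N$-dimensional space, again denoted by $A$, and $g,h\in{\rm GL}(A)$ with $gh=e(-a/N)hg$. Its sections are the functions with $s(w+1)=gs(w)$ and $s(w+\eta)=e(-aw/N)hs(w)$. The pair $g,h$ acts irreducibly. Our \textit{matrix weight} is Belavin's $R$-matrix~\cite{Be},
\begin{equation}\label{eq:R}
R^A(w)=R^A(w,\sigma)=\frac1N\sum_{i,j=0}^{N-1}e\Bigl(-\frac{ajw}N\Bigr)\,
\phi\Bigl(w,\sigma-\frac{a(i+j\eta)}N\Bigr)\,g^ih^j\otimes(g^ih^j)^{-1}.
\end{equation}
It commutes with $g\otimes g$ and $h\otimes h$. It has simple poles on $\Lambda$, has residue $P$ at $0$, and satisfies
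\begin{equation}\label{eq:Rper}
R(w+1)=g_1R(w)g_1^{-1},\qquad R(w+\eta)=e(-\sigma)h_1R(w)h_1^{-1}.
\end{equation}
The last three properties determine $R^A$, because a nontrivial line bundle of degree zero has no nonzero holomorphic section. We refer to this as \textit{uniqueness}. It gives $R_{21}(-w,\sigma)=-R_{12}(w,-\sigma)$. We also have the Yang--Baxter equation and unitarity (see~\cite{Be,CKS}),
\begin{gather}
R_{12}(w)R_{13}(w+w')R_{23}(w')=R_{23}(w')R_{13}(w+w')R_{12}(w),\label{eq:YB}\\
R_{12}(w)R_{21}(-w)=\wp(\hbar)-\wp(w).\label{eq:unit}
\end{gather}
Uniqueness and \eqref{eq:unit} need only $\hbar\notin\Lambda$.

Let $\cL$ be the line bundle with multipliers $1$ and $e(-\sigma)$. Then $R^A(w-w')$ is the unique section of $\End A\boxtimes\End A$, twisted by the pullback of $\cL$ under $w-w'$, with a simple pole of residue $P$ on the diagonal. Thus $R^A$ is an algebraic object, and it does not change when $A$ is tensored with a line bundle. In particular, everything in Sections~\ref{sec:weights}--\ref{sec:fact} remains valid over any field that is abstractly isomorphic to $\C$.

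Put $\rel_A=\im R^A_{21}(-\hbar)$, and let $S(A)=\bigoplus_dS^d(A)$ be the quotient of the tensor algebra of $A$ by the ideal generated by $\rel_A$. Suppose $a\equiv-k \pmod N$. By uniqueness and the transformation rules in \cite[Section~2]{CKS}, the operator $PR^A(-Nz)$ is, in a suitable basis, a scalar multiple of the operator $R_{N,k,\sigma}(z)$ of that paper. Hence
\begin{equation}\label{eq:SQ}
S(A)\cong Q_{N,k}(E,\sigma).
\end{equation}
We shall use the following results.

\begin{Theorem}[Chirvasitu, Kanda and Smith \cite{CKS}]\label{thm:CKS}
Let $N\ge2$ and let $\sigma$ have infinite order.
\begin{enumerate}
\item[\rm(i)] $\dim S^d(A)=\binom{d+N-1}{d}$. The ranks of $R(-\hbar)$ and $R(\hbar)$ are $\binom N2$ and $\binom{N+1}2$.
\item[\rm(ii)] The quadratic dual of $S(A)$ has Hilbert series $(1+t)^N$. In particular, the tensors in $A^{\otimes N}$ that lie in $\rel_A$ in each pair of adjacent slots form a line $\C\varepsilon_A$.
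\item[\rm(iii)] The kernel of $A^{\otimes d}\to S^d(A)$ is the kernel of $(R_{d-1,d})\cdots(R_{2d}\cdots R_{23})(R_{1d}\cdots R_{12})$, where $R_{ij}=R_{ij}((j-i)\hbar)$.
\end{enumerate}
\end{Theorem}

\begin{Definition}
Let $A$, $B$ be stable bundles of rank $N$ and let $D$ be a $\C$-algebra. An \textit{$L$-operator} $T\colon A\to B$ over $D$ is a finite sum $T(w)=\sum f_i(w)\otimes d_i$, with $f_i$ meromorphic sections of $\Hom(A,B)$ and $d_i\in D$, such that
\begin{equation}\label{eq:RTT}
R^B_{12}(w-w')T_1(w)T_2(w')=T_2(w')T_1(w)R^A_{12}(w-w').
\end{equation}
It is \textit{invertible} if it has an inverse that is again such a finite sum. It is a \textit{unit} at a point if both $T$ and $T^{-1}$ are regular there. We write $T(w)\otimes T(w')$ for $T_1(w)T_2(w')$.
\end{Definition}

A product of $L$-operators whose entries commute with each other is an $L$-operator. The inverse of an invertible $L$-operator is an $L$-operator for the parameter $-\sigma$.

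Given coprime $n>k\ge1$, put $c=\gcd(n,k+1)$, $m=n/c$ and $a'=-(k+1)/c$. Choose $a$ with $aa'\equiv1\pmod m$. Then $a'(a+c)\equiv-k\pmod m$, so $a+c$ is coprime to $m$ as well.

\begin{Proposition}\label{prop:pres}
Let $A$ and $B$ be stable of rank $m$ and of degrees $a$ and $a+c$. Let $\sigma=c\tau$, so that $\hbar=n\tau$. Let $f_1,\dots,f_n$ be a basis of the space $H$ of holomorphic maps $A\to B$, and put $T(w)=\sum f_i(w)x_i$. The algebra with generators $x_i$ and relations \eqref{eq:RTT} is isomorphic to $Q_{n,k}(E,\tau)$.
\end{Proposition}

\begin{proof}
Define $\cR(z)\in\End(H\otimes H)$ by
\begin{align}
\bigl(\cR(z)(f\otimes f')\bigr)\Bigl(w_1+\frac\hbar c,\,w_2-\frac zc\Bigr)
={}&R^B\Bigl(w_1-w_2,\frac\hbar m\Bigr)\Bigl[f(w_1)\otimes f'\Bigl(w_2+\frac{\hbar-z}c\Bigr)\Bigr]\nonumber\\
&-\Bigl[f'\Bigl(w_1+\frac{\hbar-z}c\Bigr)\otimes f(w_2)\Bigr]R^A\Bigl(w_1-w_2,\frac zm\Bigr).\label{eq:Rop}
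\end{align}
This is legitimate, as both terms have the required multipliers and their poles at $w_1=w_2$ cancel. The relations \eqref{eq:RTT} span the image of the transpose $\cR(\hbar)^t$ in $H^*\otimes H^*$.

By \eqref{eq:R}, $\cR(z)$ has simple poles on $\Lambda$, with residue $-P$ at $0$. Let $g$, $h$ be the matrices of $A$. Uniqueness gives, for any value of the second argument,
\[
R^A\bigl(w,\sigma'+\tfrac1m\bigr)=g_1^{a'}R^A(w,\sigma')g_2^{-a'},\qquad
R^A\bigl(w,\sigma'+\tfrac\eta m\bigr)=e(-w/m)\,h_1^{a'}R^A(w,\sigma')h_2^{-a'}.
\]
The formulas $(\mathsf gf)(w)=f(w+1/c)g^{-a'}$ and $(\mathsf hf)(w)=e(w/m)f(w+\eta/c)h^{-a'}$ define operators on $H$ with $\mathsf{gh}=e((1+ca')/n)\mathsf{hg}=e(-k/n)\mathsf{hg}$. Substitution into \eqref{eq:Rop} yields
\[
\cR(z+1)=\mathsf g_2\cR(z)\mathsf g_2^{-1},\qquad \cR(z+\eta)=e(\tau)\,\mathsf h_2\cR(z)\mathsf h_2^{-1}.
\]
By uniqueness, $P\cR(-z)^tP=R^V(z,\tau)$, where $V$ is the bundle of rank $n$ and degree $-k$ given by $H^*$, $\mathsf g^t$ and $\mathsf h^t$. So $\im\cR(\hbar)^t=\rel_V$, and \eqref{eq:SQ} applies.
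\end{proof}

For $m=1$ the relations \eqref{eq:RTT} say that the $x_i$ commute. Hence $\rel_V$ is the space of antisymmetric tensors whenever $V$ has degree one.

From now until the end of Section~\ref{sec:fact} we assume $N\ge2$. By \eqref{eq:RTT}, $T(w)\otimes T(w-\hbar)$ maps $\rel_A$ into $\rel_B\otimes D$. We can therefore define the \textit{quantum determinant} $\Delta_T$ by
\begin{equation}\label{eq:qdet}
T(w)\otimes T(w-\hbar)\otimes\cdots\otimes T(w-(N-1)\hbar)\,\varepsilon_A=\varepsilon_B\,\Delta_T(w).
\end{equation}
It is a $D$-valued section of a line bundle $\cM(A,B)$ of degree $\deg B-\deg A$. Tensoring $A$ with a line bundle $\cN$ of degree zero multiplies $\cM(A,B)$ by $\cN^{-N}$. The quantum determinant is multiplicative for factors with commuting entries. Inverting \eqref{eq:qdet} and reversing the slots gives $\Delta_{T^{-1}}(w-(N-1)\hbar)=\Delta_T(w)^{-1}$.

\begin{Lemma}\label{lem:qdet}
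\begin{enumerate}
\item[\rm(i)] $T(w)C(w)=\Delta_T(w)\cdot1$ for a matrix $C(w)$ whose entries are multilinear in the entries of $T(w-\hbar),\dots,T(w-(N-1)\hbar)$.
\item[\rm(ii)] $R^A(w)$ is an $L$-operator over $\End A$, with quantum determinant $\gamma_A\,\theta(w+\hbar)/\theta(w)$ for some $\gamma_A\in\C^\times$.
\item[\rm(iii)] $\gamma_B\,\Delta_T(w)T(w')=\gamma_A\,T(w')\Delta_T(w)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Write $\varepsilon_B=\sum e_i\otimes\varepsilon^i$ with $e_i$ a basis of $B$. The line $\C\varepsilon_B$ is stable under the diagonal action of $g$ and $h$, so the $\varepsilon^i$ are linearly independent. Apply dual functionals to the last $N-1$ slots of \eqref{eq:qdet}.

(ii) The first claim is \eqref{eq:YB}. The quantum determinant is given by $R_{10}(w)R_{20}(w-\hbar)\cdots\varepsilon_A$. It commutes with $g$ and $h$, so it is a scalar, and it is not identically zero. For $1\le j<N$, its residue at $w=j\hbar$ contains the factor $R_{j0}(\hbar)P_{j+1,0}=P_{j+1,0}R_{j,j+1}(\hbar)$. Here $R_{j,j+1}(\hbar)$ commutes with the factors to its right and kills $\varepsilon_A$ by \eqref{eq:unit}. So there is at most a simple pole at $0$, and the multipliers are $1$ and $e(-\hbar)$.

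(iii) Move $T_0(w')$ through the product in \eqref{eq:qdet} by \eqref{eq:RTT}, and use (ii).
\end{proof}

\section{An algebra of vector-valued elliptic commuting variables}\label{sec:alg}

In this section $D$ is a division algebra, $T\colon A\to B$ is an invertible $L$-operator over $D$, and $R=R^B$. Matrices act from the left on right $D$-vector spaces. An \textit{orbit} is a coset of $\Z\hbar$ in $E$. We say that $T$ has a \textit{simple zero} at $u$ if $T$ is regular on the orbit of $u$, and $\Delta_T$ vanishes to order one at $u$ and nowhere else on this orbit.

\begin{Lemma}\label{lem:shift}
Let $T$ have a simple zero at $u$. Then $T$ is a unit at the other points of the orbit, $T^{-1}$ has a simple pole at $u$, and $T(u)$ has corank one. If $\ell\ne0$ is a row vector with $\ell T(u)=0$, then
\begin{equation}\label{eq:shift}
\ell_1R_{01}(w-u)T_0(w)=T'_0(w)\ell_1
\end{equation}
for an invertible $L$-operator $T'$ over $D$ with target $B$. It has a simple zero at $u-\hbar$, and it keeps the simple zeros of $T$ on all other orbits.
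\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:qdet}(i), $T^{-1}$ is regular on the orbit apart from at most a simple pole at $u$. Let $\ell\colon B\otimes D\to Y$ be the cokernel of $T(u)$. Then $Y\neq0$, since otherwise $\Delta_T(u)\ne0$ by \eqref{eq:qdet}.

The product $R_{01}(w-u)T_0(w)$ is an $L$-operator over $\End B\otimes D$. By \eqref{eq:RTT} it preserves the image of $T_1(u)$. So it induces an invertible $L$-operator $T'$ over $\End_DY$ that satisfies \eqref{eq:shift}. Its residue at $u$ is induced by $P_{01}T_0(u)=T_1(u)P_{01}$ and therefore vanishes. By Lemma~\ref{lem:qdet}(ii), $\Delta_{T'}$ is induced by
\[
\gamma_B\,\Delta_T(w)\,\theta(w-u+\hbar)/\theta(w-u).
\]
It only remains to prove $\dim Y\le1$.

By Lemma~\ref{lem:qdet}(i), $T'$ is a unit at $u+\hbar$. Hence $\ell_1T_0(w)^{-1}R_{01}(w-u)^{-1}=T'_0(w)^{-1}\ell_1$ is regular there. By \eqref{eq:unit} this means that $\ell_1T_0(u+\hbar)^{-1}$ kills $\rel_B\otimes D$ in the slots $0,1$. Now consider the surjection
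\[
\ell_d\,\bigl(T(u+(d-1)\hbar)\otimes\cdots\otimes T(u+\hbar)\bigr)^{-1}\colon\ B^{\otimes d}\otimes D\longrightarrow A^{\otimes(d-1)}\otimes Y.
\]
It kills $\rel_B$ in the last two slots, and it takes $\rel_B$ to $\rel_A$ in each other pair of adjacent slots. So $\dim S^d(B)\ge\dim Y\cdot\dim S^{d-1}(A)$. For $d\ge N$, Theorem~\ref{thm:CKS}(i) gives $\dim Y<2$.
\end{proof}

The vector $\ell$ is our analogue of a variable $X_i$: moving it past $T$ shifts one zero and produces a matrix weight. We next describe the monomials in these variables.

Fix $w_1,\dots,w_r\in\C$ on distinct orbits, and let $\Sigma$ be the union of these orbits. Put $u_{i+rd}=w_i-d\hbar$ for $1\le i\le r$ and $d\ge0$. Abbreviate $R_{jl}=R_{jl}(u_j-u_l)$, and let
\[
\sL_j(w)=R_{0j}(w-u_j)\cdots R_{01}(w-u_1).
\]
We regard $B^{\otimes j}$ as a module over the entries of $\sL_j(w)$ with respect to the slot $0$, for all $w$. Put
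\begin{equation}\label{eq:J}
J_j=0\quad(j\le r),\qquad J_j=J_{j-1}\otimes B+\im(R_{j,j-1}\cdots R_{j1})\quad(j>r),\qquad W_j=B^{\otimes j}/J_j.
\end{equation}

\begin{Lemma}[normal form]\label{lem:normal}
Let $d_i$ be the number of points among $u_1,\dots,u_j$ on the orbit of $w_i$. Then $J_j$ is a submodule, $W_j\cong S^{d_1}(B)\otimes\cdots\otimes S^{d_r}(B)$, and the entries of the $\sL_j(w)$ generate $\End W_j$.
\end{Lemma}

\begin{proof}
Any sequence of points defines an operator $\sL$, and hence a module, in the same way. By \eqref{eq:YB}, for a string $u,u-\hbar,\dots,u-(d-1)\hbar$ the module structure descends to $S^d(B)$. Call this module $S^d[u]$. Again by \eqref{eq:YB}, two adjacent slots on different orbits can be interchanged by an invertible $R$-matrix, and interchanging two whole strings in this way respects their relations. So the module $\bigotimes_iS^{d_i}[w_i]$ is independent of the order of its factors, up to isomorphism.

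We show by induction that $W_j$ is this module. This is clear for $j\le r$. For $j>r$, order the factors of $W_{j-1}$ so that the string on the orbit of $u_j$ comes last. Then $R_{j,j-1}\cdots R_{j1}$ becomes $R_{j,j-1}(-\hbar)$ times an invertible operator. Its image is $\rel_B$ in the last two slots, as required.

For the last claim we use induction on $\sum d_i$. Write $W=S^d[u]\otimes W'$ with $d\ge1$, and put $W^-=S^{d-1}[u-\hbar]\otimes W'$. Multiplication is a surjection $\mu\colon B\otimes W^-\to W$, with components $\mu_\alpha\colon W^-\to W$, and
\begin{equation}\label{eq:mu}
\sL_W(w)\,\mu=\mu\,\sL_{W^-}(w)R_{01}(w-u).
\end{equation}
By \eqref{eq:unit} and Theorem~\ref{thm:CKS}(iii), the operator $\sL_{W^-}(u)$ on $B\otimes W^-$ has the same kernel as $\mu$. It thus induces an injection $\partial\colon W\to B\otimes W^-$, with components $\partial_\beta$. Let $\mathcal A$ be the algebra generated by the entries of $\sL_W$. The residue of \eqref{eq:mu} at $u$ shows that $\mu_\alpha\partial_\beta\in\mathcal A$. Multiplying \eqref{eq:mu} by $R_{01}^{-1}$ and using the induction hypothesis gives $\mu_\alpha\End(W^-)\subset\sum_{\alpha'}\mathcal A\mu_{\alpha'}$. Hence $\mathcal A$ contains all $\mu_\alpha\End(W^-)\partial_\beta$, and these span $\End W$.
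\end{proof}

Assume now that $T$ has simple zeros at $w_1,\dots,w_r$. Put $T^{(0)}=T$, and apply Lemma~\ref{lem:shift} to $T^{(j-1)}$ at $u_j$ to obtain a row vector $\ell^{(j)}$ and an $L$-operator $T^{(j)}$. Define a nonzero linear map $\pi_j\colon B^{\otimes j}\to D$ by
\[
\pi_j(v_1\otimes\cdots\otimes v_j)=\ell^{(j)}(v_j)\cdots\ell^{(1)}(v_1).
\]
Iterating \eqref{eq:shift}, we get
\begin{gather}
\pi_j\,\sL_j(w)\,T_0(w)=T^{(j)}_0(w)\,\pi_j,\label{eq:iter}\\
\pi_j\,R_{j,j-1}\cdots R_{j1}\,T_j(u_j)=0.\label{eq:kill}
\end{gather}
By \eqref{eq:iter}, $\ker\pi_j$ is a submodule. It contains $J_j$ by \eqref{eq:kill}, since $T(u_j)$ is invertible for $j>r$. Lemma~\ref{lem:normal} now gives
\begin{equation}\label{eq:ker}
\ker\pi_j=J_j.
\end{equation}
The spaces $J_j$ depend only on the differences of the $w_i$. So \eqref{eq:ker} also holds for the maps $\pi_j'$ built from $T^{(rd)}$, and $\pi_{rd+j}(y\otimes x)=\pi'_j(x)\pi_{rd}(y)$ for $y\in B^{\otimes rd}$ and $x\in B^{\otimes j}$. This shows that the following product is well defined and has no zero divisors.

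\begin{Definition}\label{def:S}
The \textit{algebra of vector-valued elliptic commuting variables} attached to $B$ and $w_1,\dots,w_r$ is $\cS=\bigoplus_{d\ge0}\cS_d$, where $\cS_d=W_{rd}$ and $xy$ is the class of $y\otimes x$.
\end{Definition}

As $\dim\cS_d=\binom{d+N-1}d^r$ grows polynomially, $\cS$ is a graded Ore domain on both sides. Let $D_1$ be the division algebra of fractions $y^{-1}x$ with $x,y\in\cS_d$ for some $d$. We identify it with a subalgebra of $D$ through $y^{-1}x\mapsto\pi_{rd}(y)^{-1}\pi_{rd}(x)$. For $f\in D_1$ put
\[
L_w(f)=T(w)\,f\,T(w)^{-1}.
\]

\begin{Proposition}\label{prop:S}
\begin{enumerate}
\item[\rm(i)] There are nonzero row vectors $\xi_i$ over $D_1$ with $\xi_iT(w_i)=0$.
\item[\rm(ii)] $L_w(f)$ has coefficients in $D_1$ and is regular outside $\Sigma$.
\item[\rm(iii)] If $L_w(f)=f\cdot 1$ for all $w$, then $f\in\C$.
\item[\rm(iv)] Let $e_\alpha$ be a basis of $B$ and $w\notin\Sigma$. Every element of $B\otimes D_1$ has the form $\sum_\alpha L_w(f_\alpha)e_\alpha$.
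\end{enumerate}
Moreover, $D_1$, the $\xi_i$ and $L_w$ depend only on $B$ and $w_1,\dots,w_r$, and not on $T$.
\end{Proposition}

\begin{proof}
(i) By \eqref{eq:kill}, $\pi_rR_{i,i-1}\cdots R_{i1}T_i(w_i)=0$. Insert fixed nonzero vectors into the slots other than $i$, and divide the resulting row vector on the left by one of its entries. These entries are nonzero by \eqref{eq:ker}.

(ii) For $y\in\cS_d$ define a matrix $\sM_w(y)$ over $\cS_d$ by $\sM_w(y)v=\sL_{rd}(w)(v\otimes y)$. Then $\sM_w(xy)=\sM_{w+d\hbar}(x)\sM_w(y)$. For $w\notin\Sigma$ the operator $\sL_{rd}(w)$ is invertible, so
\begin{equation}\label{eq:free}
\text{every element of $B\otimes\cS_d$ is uniquely of the form }\textstyle\sum_\alpha\sM_w(y_\alpha)e_\alpha.
\end{equation}
Let $y\ne0$ and $w\notin\Sigma$, and suppose $\sM_w(y)\kappa=0$ with $\kappa\in B\otimes\cS_l$. Write $\kappa=\sum\sM_{w-l\hbar}(y_\alpha)e_\alpha$. Then $\sum\sM_{w-l\hbar}(yy_\alpha)e_\alpha=0$, so all $yy_\alpha$ vanish and $\kappa=0$. Thus $\sM_w(y)$ is invertible over the quotient ring of $\cS$. By \eqref{eq:iter},
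\[
L_w(y^{-1}x)=\sM_w(y)^{-1}\sM_w(x).
\]
This proves (ii). The formulas obtained for $\xi_i$ and $L_w$ do not involve $T$.

(iii) The space $\{y\in\cS_d: yf\in\cS_d\}$ is nonzero for some $d$. For $y$ in it we have $\sM_w(yf)=\sM_w(y)f$. So it is a submodule, and right multiplication by $f$ is a module map from it to $\cS_d$. By Lemma~\ref{lem:normal} this map is a scalar.

(iv) Write the element as $\kappa x^{-1}$ with $\kappa\in B\otimes\cS_l$ and $x\in\cS_l$. The requirement $\sM_w(y)\kappa\in B\otimes\cS_dx$ imposes at most $N(\dim\cS_{d+l}-\dim\cS_d)$ linear conditions on $y\in\cS_d$. For large $d$ it has a solution $y\neq0$. Apply \eqref{eq:free} to $\sM_w(y)\kappa x^{-1}$ and take $f_\alpha=y^{-1}y_\alpha$.
\end{proof}

\section{A factorization theorem for $L$-operators}\label{sec:fact}

We need vector bundles with coefficients in a division algebra $D$. A \textit{$D$-sheaf} is a coherent sheaf $X$ of right $\cO_E\otimes D$-modules. Its cohomology is finite-dimensional over $D$. We define its rank and degree by its Hilbert polynomial, $\chi(X\otimes\cN)=\deg X+\rk X\deg\cN$ for line bundles $\cN$. By Serre's vanishing theorem, a nonzero $D$-sheaf of rank zero has positive degree. A \textit{$D$-bundle} is a $D$-sheaf without such subsheaves. Slopes, stability, and the Harder--Narasimhan and Jordan--H\"older filtrations are then defined as usual. For a vector bundle $G$ on $E$ we have
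\begin{equation}\label{eq:RR}
\chi(G^*\otimes X)=\rk G\deg X-\deg G\rk X,\qquad \Hom_D(X,G\otimes D)=\Ext^1(G,X)^*.
\end{equation}
The first formula follows by filtering $G$ by line bundles. The second follows from Serre duality by presenting $X$ by sheaves of the form $G'\otimes D$.

If $K\supset\C$ is a subfield of $D$ and $G$ is a semistable bundle on $E_K$, then $G\otimes_KD$ is semistable. Indeed, there is a bundle $G_0$ on $E$ of the same slope with $\Hom(G_0,G)=0$, and a subsheaf of larger slope would contradict \eqref{eq:RR}. If rank and degree are coprime, semistability implies stability.

\begin{Theorem}[factorization theorem]\label{thm:fact}
Let $T\colon A\to B$ be an invertible $L$-operator over a division algebra $D$, with simple zeros at $w_1,\dots,w_r$. Let $\Sigma$ be the union of their $r$ orbits, and assume that $\deg B-r$ is coprime to $N$. Then $T=UT'$, where $T'\colon A\to G$ is an invertible $L$-operator and $G$ is stable of degree $\deg B-r$. The factor $T'$ is a unit on $\Sigma$, and $U$ is a unit outside $\Sigma$. Outside $\Sigma$ the quantum determinants of $T$ and $T'$ have the same orders.
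\end{Theorem}

\begin{proof}
\textit{Step 1. Two forms of one bundle.} Let $D_1$ be as in Section~\ref{sec:alg}, let $Z$ be its centre, and let $D_2$ be its centralizer in $D$. The algebra $D_1\otimes_ZD_2$ is simple, so it embeds into $D$.

Let $F_1\subset B\otimes D_1$ be the sheaf of sections $v$ with $\xi_iv(w_i)=0$ for all $i$, and let $F=F_1\otimes_{D_1}D$. By Lemma~\ref{lem:shift}, $F$ equals $T(A\otimes D)$ on $\Sigma$, and it equals $B\otimes D$ elsewhere. By Proposition~\ref{prop:S}(ii), each $L(f)$ is an endomorphism of $F_1$. Hence $T^{-1}F$ is stable under left multiplication by $D_1$.

The sheaf $T^{-1}F$ is a modification of $A\otimes D$ at finitely many points. It is therefore described by a subspace of a finite-dimensional space of $D$-valued jets. The reduced echelon basis of this subspace is invariant under conjugation by $D_1$. So $T^{-1}F=F_2\otimes_{D_2}D$ for a $D_2$-bundle $F_2$. Both $F_1$ and $F_2$ have rank $N$ and degree $\deg B-r$.

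\textit{Step 2. $F_1$ is stable.} Let $\mu_-$ be the least slope of a quotient of $F_1$, and $\mu_+$ the greatest slope of a subsheaf of $F_2$. It is enough to refute $\mu_-<\mu_+$. Assume this inequality, and choose a fraction $\mu$ in the open interval $(\mu_-,\mu_+)$ with the least possible denominator $q$. Let $G$ be any stable bundle on $E$ of slope $\mu$, so that $\rk G=q$. By \eqref{eq:RR} there are nonzero maps
\[
t\colon F_1\to G\otimes\cL^{-1}\otimes D_1,\qquad s\colon G\to F_2.
\]
Fix a general point $w'$. By \eqref{eq:RTT},
\[
t_1(w)\,T_2(w')^{-1}R^B_{12}(w-w')\,(Ts)_1(w)=(tT)_1(w)\,R^A_{12}(w-w')T_2(w')^{-1}s_1(w).
\]
The left-hand side is regular outside $\Sigma\cup\{w'\}$, and the right-hand side is regular on $\Sigma$. The trace over $G$ is thus an elliptic function of $w$ with at most one simple pole. Its residue at $w'$ vanishes, which says that $\sum_it_{i\alpha}(w')s_{\beta i}(w')=0$ for all $\alpha$, $\beta$.

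Write $t=\sum_j d_jt^j$, with $d_j\in D_1$ linearly independent over $Z$ and $t^j$ defined over $Z$. Since $s$ has coefficients in $D_2$, we obtain $s\circ t^j=0$ for all $j$. Let $G'$ be the saturated subsheaf of $G_Z$ for which $G'\otimes\cL^{-1}$ is generically spanned by the images of the $t^j$, and put $G''=G_Z/G'$. Then $t$ maps into $G'\otimes\cL^{-1}\otimes_ZD_1$, with nonzero composition to each quotient bundle over $Z$, and $s$ factors through $G''$. In particular $G'$ and $G''$ are both nonzero.

All Harder--Narasimhan slopes of $G'$ lie in $[\mu_-,\mu)$ and have denominators less than $q$. So they equal $\mu_-$. Likewise the least Harder--Narasimhan slope of $G''$ lies in $(\mu,\mu_+]$, so it equals $\mu_+$. The denominators $q_\pm$ of $\mu_\pm$ therefore satisfy $q_-\le\rk G'$ and $q_+\le\rk G''$. The mediant of $\mu_-$ and $\mu_+$ shows that $q\le q_-+q_+$. Hence $G'$ and $G''$ are stable, of ranks $q_-$, $q_+$ and of slopes $\mu_-$, $\mu_+$.

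Now $F_1$ has only finitely many isomorphism classes of stable quotients of slope $\mu_-$, and $F_2$ has only finitely many of stable subsheaves of slope $\mu_+$. As $Z$ is central in both $D_1$ and $D_2$, this leaves finitely many possibilities for $G'$ and $G''$, and thus for $\det G$. But $G$ was arbitrary, a contradiction.

\textit{Step 3. The modulus of $F_1$ is central.} Let $E'$ be the curve that parametrizes the stable bundles $G_x$ of rank $N$ and degree $\deg B-r$. Let $\mathfrak F$ be the Fourier--Mukai equivalence with fibres $\mathfrak F(X)_x=\operatorname{RHom}(G_x,X)$. Up to a shift it sends $G_x$ to a skyscraper of length one (see \cite[Chapter~14]{P2}). The transform of $F_1$ is the two-term complex
\[
\mathfrak F(B)\otimes D_1\longrightarrow\textstyle\bigoplus_i\mathfrak F(\cO_{w_i})\otimes D_1.
\]
Its terms are $D_1$-bundles of equal rank whose degrees differ by one. The kernel on the fibre at $x$ is $\Hom(G_x,F_1)$, which by stability is nonzero for at most one $x$. So the map is injective, and its cokernel is one-dimensional over $D_1$. Functions on $E'$ act on this cokernel through a point $p$ of $E'$ whose coordinates generate a subfield $K$ of $D_1$. Inverting $\mathfrak F$, we get an isomorphism
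\[
U\colon G_p\otimes_KD_1\to F_1,
\]
and the endomorphisms of $G_p\otimes_KD_1$ are the left multiplications by elements that commute with $K$.

Hence $L(f)=U\nu(f)U^{-1}$ for a ring endomorphism $\nu$ of $D_1$ whose image commutes with $K$. By Proposition~\ref{prop:S}(iv), $D_1^N$ is generated by $N$ elements as a left $\nu(D_1)$-module. So $\nu$ is surjective, and $K\subset Z$.

\textit{Step 4. Transport of the $R$-matrix.} Write $U$ as a matrix in a rational frame of $G_p$ that is regular at the $w_i$, and put $T'=U^{-1}T$. Then $T'f=\nu(f)T'$ for $f\in D_1$, and therefore
\begin{equation}\label{eq:split}
T(v_1)\otimes\cdots\otimes T(v_j)=\bigl[U(v_1)\otimes\nu U(v_2)\otimes\cdots\otimes\nu^{j-1}U(v_j)\bigr]\bigl[T'(v_1)\otimes\cdots\otimes T'(v_j)\bigr].
\end{equation}
By \eqref{eq:RTT}, the following two expressions define the same operator:
\begin{align}
PR'&=\bigl[U(w')\otimes\nu U(w)\bigr]^{-1}PR^B(w-w')\bigl[U(w)\otimes\nu U(w')\bigr]\nonumber\\
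&=\bigl[T'(w')\otimes T'(w)\bigr]PR^A(w-w')\bigl[T'(w)\otimes T'(w')\bigr]^{-1}.\label{eq:Rprime}
\end{align}
By the first expression, $R'$ has coefficients in $D_1$ and a simple pole of residue $P$ on the diagonal. As a map of bundles it can have further poles only on $w=w_i$ or $w'=w_i$, and the second expression excludes these.

Over the algebraic closure of the field generated by $K$ and $\nu(K)$, write $G_{\nu(p)}=G_p\otimes\cN$. Then $R'$ has the properties that characterize the $R$-matrix of $G_p$, with $\cL\otimes\cN$ in place of $\cL$. Let $\hbar'$ be the corresponding value of $\hbar$. If $\hbar'=0$, then $G_p\otimes\cL\otimes\cN\cong G_p$, and the trace of $R'$ in the first slot is an elliptic function with exactly one simple pole, which is impossible. So $R'$ is that $R$-matrix, by uniqueness. It has rank $\binom N2$ at $w-w'=-\hbar$. Thus $\hbar'=\pm\hbar$ by \eqref{eq:unit}, and $\hbar'=\hbar$ by Theorem~\ref{thm:CKS}(i).

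Consequently $\cN^N$ is trivial and $\nu(p)=p$. This gives $L(f)=f$ for $f\in K$, so $K=\C$ by Proposition~\ref{prop:S}(iii). Then $G=G_p$ is a bundle on $E$, we have $R'=R^G(w-w')$ by uniqueness, and \eqref{eq:Rprime} says that $T'$ is an $L$-operator. The claims on units hold by construction. The claim on quantum determinants follows by applying \eqref{eq:split} to $\varepsilon_A$.
\end{proof}

To apply the theorem we need $L$-operators to start from, and scalar shift variables provide them. Let $V$ be the dual of the space of entire functions with $f(x+1)=f(x)$ and $f(x+\eta)=e(-Nx)f(x)$. It describes a bundle of rank $N$ and degree one. Let $\psi(w,x)\in V$ be the evaluation at $x+w/N$. The transpose of \eqref{eq:Rop}, for $m=1$ and $c=N$, is the vertex--face relation (cf.~\cite{JMO})
\begin{align}
R^V(w-w')\,\psi(w,x)\otimes\psi(w',y+\sigma)={}&\phi(y-x,\hbar)\,\psi(w,x+\sigma)\otimes\psi(w',y)\nonumber\\
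&+\phi(x-y,w-w')\,\psi(w,y+\sigma)\otimes\psi(w',x).\label{eq:VF}
\end{align}
Let $\Psi(w,\lambda)$ be the matrix with columns $\psi_\alpha(w,\lambda)=\psi(w,\lambda_\alpha)$, $1\le\alpha\le N$. Its determinant has one simple zero in $w$ modulo $\Lambda$. We fix $\sum\lambda_\alpha$ so that this zero is $w=0$. Let $\hat\alpha$ be the vector with components $\sigma-\hbar\delta_{\alpha\beta}$, whose sum is zero. To the field of meromorphic functions of $\lambda$ we adjoin commuting invertible variables $X_\alpha$ with
\[
X_\alpha f(\lambda)=f(\lambda+\hat\alpha)X_\alpha.
\]
As in~\cite{S}, each variable shifts its own parameter by one amount and all the others by another. The result is a noetherian domain, and so is the ring built in the same way from several commuting copies of $\lambda$ and $X$. These rings have quotient division algebras. The next lemma gives a variant of Hasegawa's factorized $L$-operator~\cite{H}.

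\begin{Lemma}\label{lem:elem}
Let $u$ and $v$ lie on different orbits. Then
\[
H_{u,v}(w)=\Psi(w-u,\lambda)\operatorname{diag}(X_1,\dots,X_N)\,\Psi(w-v,\lambda)^{-1}
\]
is an invertible $L$-operator between bundles of degree one. It is regular except at $v$, its inverse is regular except at $u$, and its quantum determinant has divisor $(u)-(v+(N-1)\hbar)$.
\end{Lemma}

\begin{proof}
We have $\psi(w+1,x)=g\psi(w,x)$ and $\psi(w+\eta,x)=e(-x-w/N)h\psi(w,x)$. So the multipliers of $H=H_{u,v}$ and of its inverse do not depend on $\lambda$, and both are finite sums of the required form. The location of their poles is clear. Define matrices $p^\pm$, $q^\pm$ by their columns
\begin{align*}
p^+_{\alpha\beta}&=\psi_\alpha(w-u,\lambda)\otimes\psi_\beta(w'-u,\lambda+\hat\alpha),&
q^+_{\alpha\beta}&=\psi_\alpha(w-u,\lambda+\hat\beta)\otimes\psi_\beta(w'-u,\lambda),\\
p^-_{\alpha\beta}&=\psi_\alpha(w-v,\lambda-\hat\beta)\otimes\psi_\beta(w'-v,\lambda),&
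q^-_{\alpha\beta}&=\psi_\alpha(w-v,\lambda)\otimes\psi_\beta(w'-v,\lambda-\hat\alpha).
\end{align*}
With $\Xi=\operatorname{diag}(X_\alpha X_\beta)$ we have $H_1(w)H_2(w')=p^+\Xi(p^-)^{-1}$ and $H_2(w')H_1(w)=q^+\Xi(q^-)^{-1}$. By \eqref{eq:VF}, for both signs and for $\alpha\ne\beta$,
\[
R^Vp^\pm_{\alpha\alpha}=\phi(\hbar,w-w')q^\pm_{\alpha\alpha},\qquad
R^Vp^\pm_{\alpha\beta}=\phi(\lambda_\beta-\lambda_\alpha,\hbar)q^\pm_{\alpha\beta}+\phi(\lambda_\alpha-\lambda_\beta,w-w')q^\pm_{\beta\alpha}.
\]
The matrix of these coefficients commutes with $\Xi$, because $X_\alpha X_\beta$ fixes $\lambda_\alpha-\lambda_\beta$. This proves \eqref{eq:RTT}.

Let $\psi^\alpha(w,\lambda)\in V^*$ be the rows of $\Psi^{-1}$. For $w'=w-\hbar$ the rows of $(p^-)^{-1}$ are $\psi^\alpha(w-v,\lambda-\hat\beta)\otimes\psi^\beta(w-v-\hbar,\lambda)$. In the residue at $w=v$, both factors are theta functions that vanish at the $N-1$ points $\lambda_\gamma-\sigma$, $\gamma\ne\beta$. They are thus proportional, and their tensor product kills the antisymmetric tensors, which form $\rel_V$. So in \eqref{eq:qdet} only the last factor contributes a pole. Now $\Delta_H$ is a nonzero section of a line bundle of degree zero with at most a simple pole at $v+(N-1)\hbar$. It vanishes at $u$ by Lemma~\ref{lem:qdet}(i), since $H(u)$ is singular.
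\end{proof}

\begin{Proposition}\label{prop:exist}
\begin{enumerate}
\item[\rm(i)] $S(B)$ is a domain for every stable bundle $B$ of rank $N$.
\item[\rm(ii)] Let $A$, $B$ be stable of rank $N$ with $c=\deg B-\deg A>0$, and let $(w_1)+\dots+(w_c)$ be any divisor in the linear system $|\cM(A,B)|$. There is a holomorphic invertible $L$-operator $A\to B$ over a division algebra whose quantum determinant has this divisor.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose $r\ge1$ with $1-r\equiv\deg B\pmod N$. For (i) take $c=1$ and any $w_1$. Choose further points $w_{c+1},\dots,w_{c+r}$ and $v_1,\dots,v_{c+r}$, each on an orbit of its own. Using $c+r$ commuting copies of the variables, form the product $T=\prod_iH_{w_i,v_i}$.

Apply Theorem~\ref{thm:fact} at $w_{c+1},\dots,w_{c+r}$. After tensoring with a line bundle, the factor $T'$ has target $B$. In case (i) it has a simple zero at $w_1$. The algebra of Definition~\ref{def:S} for this single zero is the opposite of $S(B)$, which is therefore a domain.

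For (ii), the inverse of $T'$ is an $L$-operator for $-\sigma$, with simple zeros at $v_1,\dots,v_{c+r}$. Since $1-r-c\equiv\deg A\pmod N$, Theorem~\ref{thm:fact} applies at these points and gives $T'^{-1}=U'T''$. The $L$-operator $T''^{-1}=T'U'\colon A'\to B$ is a unit on all the auxiliary orbits. Elsewhere it is regular, and its quantum determinant has the same orders as $\Delta_T$. So this determinant has divisor $(w_1)+\dots+(w_c)$. It follows that $\cM(A',B)\cong\cM(A,B)$, whence $\det A'\cong\det A$ and $A'\cong A$.
\end{proof}

\section{Odesskii's conjecture on the centre by factorization}\label{sec:centre}

Let $\tau$ have infinite order, and present $Q=Q_{n,k}(E,\tau)$ as in Proposition~\ref{prop:pres}, so that now $N=m=n/c$. We first assume $m\ge2$. The quantum determinant of the universal $L$-operator has the form
\begin{equation}\label{eq:z}
\Delta(w)=\Theta_1(w)z_1+\dots+\Theta_c(w)z_c,\qquad z_i\in Q_m,
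\end{equation}
where the $\Theta_i$ are a basis of the holomorphic sections of $\cM(A,B)$.

By \eqref{eq:SQ} and Proposition~\ref{prop:exist}(i), applied with $N=n$, the algebra $Q$ is a domain. It has polynomial growth, hence a graded quotient ring. By Proposition~\ref{prop:exist}(ii), for each nonzero $\zeta\in\C^c$ there is a homomorphism to a division algebra,
\begin{equation}\label{eq:rho}
\rho_\zeta\colon Q\to D,\qquad \rho_\zeta(z_i)=\zeta_i\,\omega\quad\text{for some }\omega\ne0.
\end{equation}

\begin{Proposition}\label{prop:rational}
The elements $z_1,\dots,z_c$ are central and algebraically independent. Every central fraction of degree zero lies in the field $\K_0=\C(z_2/z_1,\dots,z_c/z_1)$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:qdet}(iii), $\gamma_Bz_ix=\gamma_Axz_i$ for all $x\in Q_1$. Since $z_1^2\ne0$, we get $(\gamma_A/\gamma_B)^m=1$. This ratio is continuous on the connected set of $\sigma$ of infinite order. It tends to $1$ as $\sigma\to0$, because $\hbar R(w)\to1$ by \eqref{eq:R}. So $\gamma_A=\gamma_B$, and the $z_i$ are central. They satisfy no homogeneous relation, by \eqref{eq:rho}.

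Let $\K$ be an algebraic closure of $\K_0$. It is abstractly isomorphic to $\C$, so our results hold over $\K$. Take $\zeta=(z_i/z_1)_i\in\K^c$ in \eqref{eq:rho}. We obtain a division algebra $D$ over $\K$, a homomorphism $\rho\colon Q\to D$, and a holomorphic $L$-operator $T$ over $D$. The zeros $w_1,\dots,w_c$ of $\Delta_T$ form the generic divisor of a complete linear system. They lie on distinct orbits, so Section~\ref{sec:alg} applies with $r=c$.

We claim that $\rho$ is injective on each $Q_d$. Let $\mathcal A_d$ be the $\K$-span of $\rho(Q_d)$. By Lemma~\ref{lem:qdet}(i), the coefficients of $T^{-1}$ lie in $\mathcal A_{m-1}\omega^{-1}$. From \eqref{eq:iter} we get
\[
T^{(j)}_0(w)^{-1}\pi_j=\pi_j\,T_0(w)^{-1}\sL_j(w)^{-1}.
\]
The residue of $T^{(j)}(w)^{-1}$ at $u_{j+1}$ is a nonzero column times $\ell^{(j+1)}$. Comparing residues gives $\kappa_{j+1}\im\pi_{j+1}\subset(\im\pi_j)\mathcal A_{m-1}\omega^{-1}$ for some nonzero $\kappa_{j+1}\in D$. By induction, $\kappa_1\cdots\kappa_j\im\pi_j\subset\mathcal A_{(m-1)j}\omega^{-j}$. So by \eqref{eq:ker} and Lemma~\ref{lem:normal},
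\[
\dim_\K\mathcal A_{(m-1)cd}\ge\binom{d+m-1}{d}^c.
\]
Choose a $\K$-basis of this space inside $\rho(Q)$, and multiply it by the images of the monomials of degree $d$ in the $z_i$. The products are linearly independent over $\C$. Hence $\dim_\C\rho(Q_{(m-1)cd+md})$ grows at least like $d^{c(m-1)+c-1}=d^{n-1}$. If $\rho$ killed a nonzero homogeneous element, this dimension would be $O(d^{n-2})$, as $Q$ is a domain with Hilbert series $(1-t)^{-n}$. This proves the claim, and $\rho$ extends to homogeneous fractions.

Let $F_1\subset B\otimes D_1$ be defined by the $\xi_i$ as in the proof of Theorem~\ref{thm:fact}. Here $T$ is a unit outside $\Sigma$, by Lemma~\ref{lem:qdet}(i), so it is an isomorphism from $A\otimes D$ to $F_1\otimes_{D_1}D$. Thus $\Hom(A,F_1)$ is one-dimensional over $D_1$. Fix a generator $U$. Then $T=U\delta$ with $\delta\in D$, and for $f\in D_1$,
\[
\delta f\delta^{-1}=U^{-1}L(f)U\in D_1.
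\]
It follows that $\rho(x)=\tilde x\delta^d$ for $x\in Q_d$, where $\tilde x\in D_1$ is computed from $U$ and $L$ alone.

Let $xy^{-1}$ be central, with $x,y\in Q_d$. Then $f=\rho(xy^{-1})=\tilde x\tilde y^{-1}$ lies in $D_1$ and commutes with $T$. By Proposition~\ref{prop:S}(iii), $f\in\K$. By the last assertion of that proposition, we get the same $f$ from every holomorphic invertible $L$-operator $A\to B$ with the zeros $w_1,\dots,w_c$. We may take for it the same $T$ over the same $D$, with the $\K$-structure of $D$ twisted by an automorphism of $\K$ over $\K_0$. Hence all such automorphisms fix $f$, and $f\in\K_0$. As $\rho$ is injective on fractions of degree zero, $xy^{-1}=f$.
\end{proof}

\begin{Theorem}\label{thm:main}
Let $n>k\ge1$ be coprime, let $c=\gcd(n,k+1)$, let $E$ be a complex elliptic curve, and let $\tau\in E$ have infinite order. The centre of $Q_{n,k}(E,\tau)$ is a polynomial ring in $c$ elements of degree $n/c$. For $k\ne n-1$ these can be taken to be the coefficients $z_1,\dots,z_c$ of the quantum determinant \eqref{eq:z}.
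\end{Theorem}

\begin{proof}
If $m=1$, that is, $k=n-1$, then $Q$ is a polynomial ring in $n$ variables by Proposition~\ref{prop:pres}. Let $m\ge2$. The centre is graded, and we denote its component of degree $d$ by $Z_d$.

Let $y\in Z_{ml}$ be nonzero, with $l\ge1$. By Proposition~\ref{prop:rational}, applied to $yz_1^{-l}$, we have $y\,p(z)=q(z)$ with coprime homogeneous polynomials $p$ and $q$. If $p$ were not constant, there would be a nonzero $\zeta\in\C^c$ with $p(\zeta)=0\ne q(\zeta)$. Applying $\rho_\zeta$ from \eqref{eq:rho} would then give a contradiction. So $y\in\C[z_1,\dots,z_c]$.

It remains to show that $Z_d\ne0$ implies $m\mid d$. By \eqref{eq:SQ}, $Q$ has graded automorphisms $g$ and $h$ with $gh=e(kd/n)hg$ on $Q_d$. The space $Z_m$ has dimension $c$, and on it $gh=e(k/c)hg$ with $e(k/c)$ a primitive $c$-th root of unity. So $g$ and $h$ act irreducibly on $Z_m$, and $g^c$ acts there as a scalar. Hence $g^c$ fixes $\K_0$. Any two nonzero elements of $Z_d$ have their ratio in $\K_0$, so $g^c$ is a scalar on $Z_d$ too. It then commutes with $h$ on $Z_d$. This means $e(kcd/n)=1$, that is, $m\mid d$.
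\end{proof}

\begin{Remark}
The construction in Section~\ref{sec:alg} can be read in terms of lattice paths in $\Z^r$, as in~\cite{S}. A unit step in the $i$th direction moves the $i$th zero by $-\hbar$ and carries a row vector $\ell$ as its weight. We followed one staircase path. Reordering its steps changes the weight by $R$-matrices, and \eqref{eq:YB} makes the outcome independent of how the reordering is done. In the commutative limit, $\cS$ is the homogeneous coordinate ring of a product of $r$ projective spaces, which parametrizes the elementary modifications of $B$ at $w_1,\dots,w_r$.
\end{Remark}

\begin{Remark}
Proposition~\ref{prop:rational} says more than the conjecture asks for, since it determines the centre of the division ring of fractions of degree zero. Also, by \eqref{eq:rho}, every point of $\operatorname{Proj}Z(Q)=\mathbb P^{c-1}$ is realized by a homomorphism from $Q$ to a division algebra. Two questions are not answered here. We do not prove that $Q$ is a free module over its centre. Nor do we treat $\tau$ of finite order, where the centre is larger (see~\cite{ST} for $Q_{3,1}$ and $Q_{4,1}$) and Lemma~\ref{lem:normal} is not available.
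\end{Remark}

\end{document}
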